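\documentclass[oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thrm}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\lra}{\longrightarrow}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\infl}{inf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{The evenness conjecture in equivariant bordism for compact Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

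\begin{abstract}
The evenness conjecture predicts that the equivariant complex bordism ring $MU^G_*$ is a free $MU_*$--module on generators of even degree. It is true for abelian groups and false for some finite groups. We prove it for every compact Lie group $G$ after localisation at any prime for which $G$ has abelian Sylow subgroups. This covers all primes not dividing the order of the Weyl group. We also show that the conjecture fails for $U(n)$, $SU(n)$ and $PU(n)$ when $n$ is large, by producing classes of odd degree. They come from a free action of a finite group on an odd--dimensional stably complex manifold which does not bound equivariantly.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\paragraph{\textbf{The coefficients of equivariant complex bordism}}
Let $G$ be a compact Lie group. The Thom spectrum $MU_G$ of tom Dieck \cite{tD70} carries Thom classes for all complex $G$--vector bundles. Its coefficient ring $MU^G_*=\pi^G_*MU_G$ receives a Pontryagin--Thom map from the bordism ring $\Omega^G_*$ of stably complex $G$--manifolds. Much of the non-equivariant theory depends on $MU_*$ being torsion free and concentrated in even degrees. The \emph{evenness conjecture} \cite{Com,GM97} is the equivariant analogue:
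\[
MU^G_*\text{ is a free }MU_*\text{--module on generators of even degree.}
\]
The same statement for $\Omega^G_*$ is the subject of Uribe's ICM address \cite{Uribe}.\\

\paragraph{\textbf{Existing work}}
Both versions hold for compact abelian groups, by work of L\"offler \cite{Lof} and Comeza\~na \cite{Com}. Beyond that, positive results concern special finite groups. Rowlett \cite{Row} treated $\Omega^G_*$ for groups with cyclic Sylow subgroups, and Hu, Kriz and Lu \cite{HKL} calculated $MU^{\Sigma_3}_*$.

Both versions fail for suitable finite groups. Samperton \cite{Sam} and \'Angel, Samperton, Segovia and Uribe \cite{ASSU} found torsion in $\Omega^G_2$. S.~Kriz \cite{SKriz} disproved the conjecture for $MU^G_*$ when $G$ is a Sylow $p$--subgroup of $GL_4(\F_p)$ and $p$ is odd. These results refute the conjunction of freeness and evenness. To our knowledge, no non-zero class of odd degree was known in either theory.\\

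\paragraph{\textbf{Connected groups}}
As far as we know, the conjecture had not been decided for any non-abelian connected group, and it was open for general $G$ even after rationalisation. The rational statement is immediate for finite groups. In positive dimension it is not, because the isotropy filtration of $MU_G$ has layers of both parities. The most promising candidates for the conjecture were the unitary groups. Their classifying spaces have only even cells, and Schwede \cite{Sch} showed that the augmentation ideal of $MU^{U(n)}_*$ is generated by a regular sequence of Chern classes.\\

\paragraph{\textbf{Main result}}
Let $T$ be a maximal torus of $G$ and put $W=N_G(T)/T$. A \textbf{Sylow $p$--subgroup} of $G$ is the preimage in $N_G(T)$ of a Sylow $p$--subgroup of $W$. For finite $G$ this is the usual notion, and if $p\nmid|W|$ it is $T$.

\begin{thrm}\
\begin{enumerate}
\item Let $G$ be a compact Lie group with abelian Sylow $p$--subgroups. Then $(MU^G_*)_{(p)}$ is a free $(MU_*)_{(p)}$--module on generators of even degree. In particular, for every compact Lie group the evenness conjecture holds rationally and at every prime not dividing $|W|$.
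\item For every odd prime $p$ there are a finite $p$--group $F$ and a closed stably complex manifold of odd dimension with a free $F$--action whose class in $MU^F_*$ is non-zero. In particular, it does not bound a compact stably complex $F$--manifold.
\item For every finite group $F$ and all sufficiently large $n$, the $MU_*$--module $MU^F_*$ is a retract of $MU^G_*$ for $G=U(n)$, $SU(n)$ and $PU(n)$. Hence, for each odd prime $p$, these rings contain non-zero $p$--torsion of odd degree once $n$ is large.
\end{enumerate}
\end{thrm}

The three parts are Theorems \ref{thm:even}, \ref{thm:odd} and \ref{thm:unitary}. Thus, for a fixed odd prime $p$, the $p$--local conjecture for $U(n)$ is true when $n<p$ and false when $n$ is large. We do not determine where the change occurs, and we construct no odd classes at the prime $2$. Parts (1) and (3) concern $MU^G_*$ only, while part (2) applies to $\Omega^F_*$ as well.\\

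\paragraph{\textbf{Contribution of this paper}}
The method comes from K\k{e}dziorek's algebraic model for rational $SO(3)$--spectra \cite{Ked}. There the category is split by idempotents of the Burnside ring, and the restriction--coinduction adjunction moves a part to a smaller group. For the toral part this group is the normaliser of the maximal torus. The idea was extended to exceptional subgroups in \cite{KedExc} and to the toral part of any group in \cite{BGK}. Greenlees \cite{Gre} organises rational $G$--spectra in general by blocks with a dominant subgroup.

We use two forms of this reduction which do not need rational coefficients. In the first, which is an instance of induction theory in the sense of Dress and tom Dieck, the unit of the adjunction splits on each $p$--local part. This leaves only the part dominated by $G$ itself. We analyse it using Euler classes, in the spirit of \cite{Lof,Com}, and Schubert strata. The representation theory required follows from the theorem of Kessar and Malle \cite{KM} on Brauer's height zero conjecture, which depends on the classification of finite simple groups.

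In the second form, we pass to the normaliser $N$ of a subgroup $H$ that has a single fixed point on $G/N$. This loses nothing on $H$--geometric fixed points. A suitable choice of $H$ transports the bordism ring of any finite group into that of $U(n)$.

The odd classes are obtained from the groups with odd Morava $K$--theory found by I.~Kriz and Lee \cite{Kriz,KL}. Using these groups against the conjecture is an idea of S.~Kriz \cite{SKriz}. Our additional step is to split off a torsion summand of Morava $E$--theory with J.~Smith's idempotent \cite[Appendix C]{Rav}, and to lift that summand through the norm map.\\

\paragraph{\textbf{Outline of the paper}}
Section \ref{sec:general} collects facts about subgroups and geometric fixed points, and proves the two reductions. Section \ref{sec:top} treats the part dominated by $G$ and proves (1). Section \ref{sec:odd} proves (2), and Section \ref{sec:unitary} proves (3).\\

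\paragraph{\textbf{Notation}}
Subgroups are closed, and representations are finite--dimensional and unitary. We write $W_GH=N_G(H)/H$, and $\chi$ for the Euler characteristic. The Grassmannian of all complex subspaces of $V$ is $\Gr(V)$. A graded $(MU_*)_{(p)}$--module is \textbf{evenly projective} if it is projective and concentrated in even degrees.

\section{General results for compact Lie groups}\label{sec:general}

Section \ref{sec:subgroups} describes chains of subgroups which the Burnside ring cannot distinguish modulo $p$. In Section \ref{sec:fixed} we calculate the geometric fixed points of $MU_G$ for a normal subgroup. Section \ref{sec:idempotents} contains the splitting and the two reductions.

\subsection{Closed subgroups}\label{sec:subgroups}

A compact Lie group is \textbf{$p$--toral} if its identity component is a torus and its group of components is a $p$--group. If $P$ is $p$--toral and $Y$ is a finite $P$--complex, then $\chi(Y)\equiv\chi(Y^P)$ modulo $p$. For a Sylow $p$--subgroup $Q$ of $G$, the number $\chi(G/Q)$ is prime to $p$, and every $p$--toral subgroup is conjugate into $Q$; see the appendix of \cite{JMO}.

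The group $Q$ maps onto every $p$--toral quotient $P$ of $G$. Indeed, if $\overline Q$ is its image, then $\chi(P/\overline Q)$ divides $\chi(G/Q)$, so $P$ has a fixed point on $P/\overline Q$. Consequently, if $Q$ is abelian, then every subgroup of $G$ has abelian Sylow $p$--subgroups, and all its $p$--toral quotients are abelian.

Let $O^p(G)$ be the smallest open normal subgroup of $p$--power index. Any subgroup $K$ containing it satisfies $O^p(K)=O^p(G)$. By a \textbf{$p$--chain} we mean a sequence $K_0\trianglelefteq K_1\trianglelefteq\dots\trianglelefteq K_m$ of subgroups with $p$--toral quotients $K_{i+1}/K_i$.

\begin{lem}\label{lem:chain}
Suppose $G$ has abelian Sylow $p$--subgroups. Every subgroup $K$ is the start of a $p$--chain ending in a subgroup $H$ for which $W_GH$ is finite of order prime to $p$.
\end{lem}
\begin{proof}
Put $K_0=K$, and let $K_{i+1}$ be the preimage in $N_G(K_i)$ of a Sylow $p$--subgroup of $W_GK_i$. We must show that this sequence becomes constant. The dimension of $K_i$ is constant from some index $j$ on. Then $W_GK_j$ is finite, and $O^p(K_i)=O^p(K_j)$ for $i\geq j$. The finite $p$--group $K_i/O^p(K_j)$ is abelian, so $K_j$ is normal in $K_i$. Hence the $K_i/K_j$ form an increasing sequence of subgroups of the finite group $W_GK_j$.
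\end{proof}

\begin{defn}
Let $O=O^p(G)$ and let $S$ be the identity component of the centre of $G$. A subgroup $K$ is \textbf{large} if $KS\supseteq O$. Since $S\subseteq O$, this is equivalent to $(K\cap O)S=O$.
\end{defn}

\begin{lem}\label{lem:large}
Suppose $G$ has abelian Sylow $p$--subgroups. If there is a $p$--chain from $K$ to $G$, then $K$ is large.
\end{lem}
\begin{proof}
Let $\mathfrak s\subseteq\fg$ be the Lie algebras of $S\subseteq G$. As $O$ is open, $\fg^O$ lies in the centre of $\fg$, and therefore in the Lie algebra of $T$. So it is fixed by the abelian group $Q\supseteq T$. Since $G=OQ$, we get $\fg^O=\fg^G=\mathfrak s$, and thus $(\fg/\mathfrak s)^O=0$.

We argue downwards along the chain. Suppose that $K'$ is large and that $K\trianglelefteq K'$ has $p$--toral quotient. The group $K'S/KS$ is $p$--toral, hence abelian. Its Lie algebra is a quotient of $\fg/\mathfrak s$ on which $O$ acts trivially, so it is zero. Therefore $K'S/KS$ is a finite $p$--group, and $KS\supseteq O^p(K'S)=O$.
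\end{proof}

\subsection{Geometric fixed points of $MU_G$}\label{sec:fixed}

For a representation $V$, let $T^j(V)$ be the Thom space of the tautological bundle over $\Gr_{\dim V+j}(V\oplus V)$. If $V'=V\oplus U$, then $L\mapsto L\oplus(U\oplus0)$ induces a map $S^U\wedge T^j(V)\to T^j(V')$. Taking the homotopy colimit along a sequence which exhausts a complete universe gives
\[
\operatorname{hocolim}_V\Sigma^{-V}\Sigma^\infty T^j(V)\simeq\Sigma^{2j}MU_G.
\]
We use the following standard properties \cite{tD70,Com,GM97}. Restriction, inflation and transfer maps are $MU_*$--linear. The underlying Borel spectrum of $MU_G$ is $MU$ with trivial action. Every complex $G$--vector bundle has a Thom isomorphism. We also use the abelian case of the conjecture.

\begin{thm}[\cite{Lof,Com}]\label{thm:abelian}
If $P$ is a compact abelian Lie group, then $MU^P_*$ is a free $MU_*$--module on generators of even degree.
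\end{thm}

Let $H$ be normal in $G$. The geometric fixed point functor $\Phi^H$, from $G$--spectra to $G/H$--spectra, is symmetric monoidal, preserves homotopy colimits and sends $\Sigma^\infty Y$ to $\Sigma^\infty Y^H$. Moreover
\begin{equation}\label{eq:phi}
\pi_*^{G/H}\Phi^HX\cong\colim_{V^H=0}\pi_*^G(S^V\wedge X),
\end{equation}
see \cite[II.9]{LMS}. Write $V=V^H\oplus V_H$ and define $G/H$--spaces
\[
B^j=\colim_V\Gr_{\dim V_H+j}(V_H\oplus V_H)^H.
\]
The subspaces $V_H\oplus 0$ give a fixed base point of $B^0$. For $H=G$ the next lemma is tom Dieck's calculation \cite{tD70}.

\begin{lem}\label{lem:fixed}
There is an equivalence
\[
\Phi^HMU_G\simeq\bigvee_{j\in\Z}\Sigma^{-2j}MU_{G/H}\wedge B^j_+
\]
which is $MU_*$--linear on homotopy groups. Under it, the composite $\Phi^H\circ\infl:MU^{G/H}_*\to\pi^{G/H}_*\Phi^HMU_G$ is induced by the base point of $B^0$. In particular, this composite has an $MU_*$--linear retraction $r$.
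\end{lem}
\begin{proof}
An $H$--invariant subspace of $V\oplus V$ is $L^H\oplus L_H$, and its fixed vectors are $L^H$. Hence
\[
T^0(V)^H=\bigvee_jT^{-j}(V^H)\wedge\Gr_{\dim V_H+j}(V_H\oplus V_H)^H_+ .
\]
This identification respects the structure maps. Multiplication by classes of $MU_*$ adds a trivial summand to $V$, so it involves only the first smash factor. The $V^H$ exhaust a complete $G/H$--universe, so we obtain the equivalence by desuspending by $V^H$ and passing to the colimit. Inflated classes are represented at stages with $V_H=0$, where the second factor is the base point. To define $r$, project to the summand $j=0$ and collapse $B^0$ to a point.
\end{proof}

\subsection{Idempotents, splitting and reductions}\label{sec:idempotents}

We recall some facts about the Burnside ring $A(G)=\pi_0^G\mathbb S$ from \cite[Chapter 5]{tD79} and \cite[Chapter V]{LMS}. It is countable, and $G$ has countably many conjugacy classes of subgroups. The marks $\varphi_K:A(G)\to\Z$, given by the degree on geometric $K$--fixed points, are jointly injective. Each element has only finitely many distinct marks, and $\varphi_K[G/H]=\chi((G/H)^K)$.

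Put $A=A(G)_{(p)}$. Its maximal ideals are the ideals $\fq(K)=\varphi_K^{-1}(p\Z_{(p)})$, and $\fq(K)$ is constant along a $p$--chain. Let $X_G$ be the space of maximal ideals, and let $D(x)$ be the set of those not containing $x$.

For $x\in A$ there is an idempotent $e$ with $D(e)=D(x)$ such that $x$ is invertible on $eA$. To see this, let $f(t)$ and $g(t)$ be the products of the factors $t-a$, where $a$ runs over the marks of $x$ which are non-units and units respectively. Then $f(x)g(x)=0$. The polynomials are monic and coprime modulo $p$, so $uf+vg=1$ for some $u,v\in\Z_{(p)}[t]$. Take $e=u(x)f(x)$. It is killed by $g(x)$, and the constant term of $g$ is a unit.

It follows that $X_G$ is a countable compact Hausdorff space with a basis of open and closed sets $D(e)$. Also, the localisation of an $A$--module $M$ at $\fq$ is $M_\fq=M/\sum_{e\in\fq}eM$, where $e$ runs over idempotents.

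\begin{prop}\label{prop:split}
Let $M$ be a graded module over $(MU_*)_{(p)}\otimes A$. If $M_\fq$ is evenly projective for all $\fq\in X_G$, then so is $M$.
\end{prop}
\begin{proof}
For an open set $U$, let $M_U$ be the sum of the $eM$ with $D(e)\subseteq U$. Then $M_\emptyset=0$ and $M_{X_G}=M$. By compactness of $D(e)$, the construction commutes with increasing unions.

If $U\neq X_G$, its complement is a non-empty countable compact Hausdorff space, so it has an isolated point $\fq$. Choose an idempotent $e$ with $D(e)\setminus U=\{\fq\}$, and put $U'=U\cup\{\fq\}$. Then $M_{U'}=M_U+eM$, and $M_U\cap eM$ is the sum of the $ee'M$ over idempotents $e'\in\fq$. Hence $M_{U'}/M_U\cong M_\fq$. Transfinite induction gives a continuous filtration of $M$ with these projective quotients, so $M\cong\bigoplus_\fq M_\fq$ as a module over $(MU_*)_{(p)}$.
\end{proof}

For a $G$--spectrum $X$, let $X_\fq$ be the telescope which inverts the idempotents outside $\fq$ on $X_{(p)}$. We call it the \textbf{part of $X$ at $\fq$}. For $H\subseteq G$ we have $\pi_*^H(X_\fq)=(\pi_*^HX)_\fq$, where $A$ acts through restriction. The geometric $K$--fixed points of $X_\fq$ vanish unless $\fq(K)=\fq$.

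The unit $X\to F_H(G_+,X)$ of the restriction--coinduction adjunction induces $\res^G_H$ on homotopy groups. The stable map $\tau:\mathbb S\to\Sigma^\infty G/H_+$, which is the trace of the diagonal of $G/H$, induces a map in the other direction. This is the transfer $\tr_H^G$, and $\tr_H^G\res^G_H$ is multiplication by $[G/H]$. The two reductions are as follows.

\begin{prop}\label{prop:dominant}
Suppose $W_GH$ is finite of order prime to $p$, and let $\fq=\fq(H)$. Then $\res^G_H:(MU^G_*)_\fq\to(MU^H_*)_\fq$ is a split monomorphism of $MU_*$--modules. If $\fq=\fq(G)$, then $H=G$.
\end{prop}
\begin{proof}
We have $\varphi_H[G/H]=|W_GH|$, so $[G/H]\notin\fq$ and $\tr_H^G\res^G_H$ is invertible after localisation. If $\fq=\fq(G)$, then $\chi((G/H)^G)\neq0$, so $H=G$.
\end{proof}

\begin{prop}\label{prop:normaliser}
Suppose $H\trianglelefteq N\subseteq G$ and $(G/N)^H$ is a single point. Then $MU_*^{N/H}$ is a retract of $MU^G_*$ as an $MU_*$--module.
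\end{prop}
\begin{proof}
A class $x\in MU^N_*$ corresponds to a graded $G$--map $\tilde x:\Sigma^\infty G/N_+\to MU_G$ whose restriction to the identity coset is $x$. We have $\tr_N^Gx=\tilde x\circ\tau$. The functor $\Phi^H\res^G_N$ is symmetric monoidal and preserves diagonals of spaces. It therefore sends $\tau$ to the corresponding map for $(G/N)^H$, which is the identity. Hence $\Phi^H\res^G_N\tr^G_Nx=\Phi^Hx$. With $r$ as in Lemma \ref{lem:fixed} for $H\trianglelefteq N$, we obtain
\[
(r\circ\Phi^H\circ\res^G_N)\circ(\tr_N^G\circ\infl)=\mathrm{id}.\qedhere
\]
\end{proof}

\section{The top part}\label{sec:top}

Throughout this section $G$ has abelian Sylow $p$--subgroups. The \textbf{top part} of $MU_G$ is $\mathcal R=(MU_G)_{\fq(G)}$. By Lemma \ref{lem:chain} and Proposition \ref{prop:dominant}, a subgroup $K$ with $\fq(K)=\fq(G)$ is joined to $G$ by a $p$--chain. By Lemma \ref{lem:large} it is large. Since geometric fixed points detect equivalences, we have:
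\begin{itemize}
\item[($\star$)] a map of $G$--spaces which is an equivalence on $K$--fixed points for all large $K$ induces an isomorphism in $\mathcal R$--homology.
\end{itemize}
We first study how representations restrict to large subgroups. We then calculate the geometric fixed points of $\mathcal R$ for the commutator subgroup, and compare them with $\mathcal R$.

\subsection{Representations of large subgroups}

Recall that $O=O^p(G)$, so that $G/O$ is a finite abelian $p$--group.

\begin{lem}\label{lem:extend}
Let $\Gamma$ be a compact Lie group with abelian Sylow $p$--subgroups, and let $N$ be an open normal subgroup of $p$--power index. Every $\Gamma$--invariant irreducible representation $\theta$ of $N$ extends to $\Gamma$.
\end{lem}
\begin{proof}
Suppose first that $\Gamma$ is finite. The $p$--block $b$ of $\theta$ is $\Gamma$--invariant, and it is covered by a unique block $B$ of $\Gamma$. A defect group $D$ of $B$ satisfies $DN=\Gamma$, and $D\cap N$ is a defect group of $b$ \cite[Chapter 9]{Nav}. The theorem of Kessar and Malle \cite{KM} states that all irreducible characters in a block with abelian defect groups have height zero. So if $\psi$ is an irreducible representation of $\Gamma$ lying over $\theta$, the $p$--parts of the degrees satisfy
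\[
\psi(1)_p=|\Gamma|_p/|D|=|N|_p/|D\cap N|=\theta(1)_p.
\]
The ratio $\psi(1)/\theta(1)$ divides $|\Gamma:N|$, which is a power of $p$. Hence it is $1$, and $\psi$ extends $\theta$.

In general, choose operators $A_g$ with $A_g\theta(n)A_g^{-1}=\theta(gng^{-1})$. Their failure to multiply defines a class in $H^2(\Gamma/N;\C^\times)$, which vanishes exactly when $\theta$ extends. Suppose that $\Gamma'\subseteq\Gamma$ maps onto $\Gamma/N$, and that $\theta'$ is an irreducible $(\Gamma'\cap N)$--subrepresentation of $\theta$ preserved by the $A_g$ for $g\in\Gamma'$. Then $\theta'$ has the same obstruction class as $\theta$. We use this twice.

First, choose a maximal torus $T$ of $\Gamma$ and a Weyl chamber. Let $\Gamma'$ be the subgroup of $N_\Gamma(T)$ preserving the chamber. It meets every component of $\Gamma$, and its identity component is $T$. Let $\theta'$ be the subspace of $\theta$ killed by the positive root vectors. It is preserved by the $A_g$ for $g\in\Gamma'$. If $Y\subseteq\theta'$ is invariant under $\Gamma'\cap N$, then the span of $Y$ under the identity component of $\Gamma$ is $N$--invariant, and it meets $\theta'$ in $Y$. So $\theta'$ is irreducible. We may thus assume that the identity component of $\Gamma$ is $T$.

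Second, the extension class of $\Gamma$ in $H^2(\pi_0\Gamma;T)$ has finite order, so it comes from the $k$--torsion $T[k]$ for some $k$. Hence a finite subgroup $\Lambda$ meets every component. The finite groups $\Gamma_m=T[m!]\Lambda$ increase, and $\bigcup_m(\Gamma_m\cap N)$ is dense in $N$. So $\theta$ is irreducible on $\Gamma_m\cap N$ for large $m$, and the finite case applies to $\Gamma_m$.
\end{proof}

\begin{prop}\label{prop:reps}
Let $U$ be an irreducible representation of $G$.
\begin{enumerate}
\item The set $\Gr(U)^O$ is finite, and it contains $\Gr(U)^K$ for every large $K$.
\item Suppose $\dim U>1$ and $U^K\neq0$ for some large $K$. Then there are proper subgroups $H\trianglelefteq I$ of $G$, with $I$ open and $I/H\cong U(1)$, and a $G$--map $G/H\to S(U)$ which is a homeomorphism on fixed points for all large subgroups.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\theta$ be an irreducible constituent of $U|_O$, with stabiliser $I$. By Clifford theory, $U$ is induced from an irreducible representation $\tilde\theta$ of $I$ which is $\theta$--isotypic on $O$. By Lemma \ref{lem:extend}, $\tilde\theta$ is the tensor product of an extension of $\theta$ with an irreducible representation of the abelian group $I/O$. So $\tilde\theta$ itself extends $\theta$. Thus $U|_O$ is the sum of the distinct conjugates of $\theta$, each occurring once, and $\Gr(U)^O$ is finite.

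The central torus $S$ acts on $U$ by scalars. If $K$ is large, then $(K\cap O)S=O$, so $K\cap O$ and $O$ have the same invariant subspaces in $U$. This proves (1). It also shows that a $K$--fixed vector spans an $O$--invariant line, which must be one of the conjugates of $\theta$.

Under the hypothesis of (2), it follows that $\dim\theta=1$. Then $|G:I|=\dim U>1$. If $S$ acted trivially, a $K$--fixed vector would be $O$--fixed. Then $U$ would be a representation of the abelian group $G/O$, which is impossible. So $\tilde\theta:I\to U(1)$ is non-trivial on the connected group $S$, and hence surjective. Let $H$ be its kernel. The orbit $G/H=G\times_IS(\tilde\theta)$ embeds in $S(U)$ as the union of the unit circles in the conjugates of $\theta$. We have just seen that this union contains all unit vectors fixed by a large subgroup.
\end{proof}

\subsection{Fixed points for the commutator subgroup}

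Let $C$ be the closure of the commutator subgroup of $G$, and put $P=G/C$. Note that $C\subseteq O$.

\begin{prop}\label{prop:commutator}
The module $\pi_*^P\Phi^C\mathcal R$ is evenly projective.
\end{prop}
\begin{proof}
The ring $A(P)$ has finite rank, so $A(P)_{(p)}$ has finitely many idempotents. Let $\varepsilon$ be the smallest one of the form $\Phi^Ce$, for an idempotent $e\notin\fq(G)$. Then $\Phi^C\mathcal R=\varepsilon(\Phi^CMU_G)_{(p)}$, and $\varphi_{K/C}(\varepsilon)=0$ unless $K$ is large. Write $h_*(Y)=\varepsilon\,\pi_*^P(MU_P\wedge Y_+)_{(p)}$. By Lemma \ref{lem:fixed}, it is enough to show that $h_*(B)$ is evenly projective, where $B=\coprod_jB^j$.

Each stage of $B$ has the form $Z=\Gr(U_1\oplus\dots\oplus U_m)^C$ with the $U_i$ irreducible. For $L\in Z$, let $L_i$ be the image of $L\cap(U_1\oplus\dots\oplus U_i)$ in $U_i$. Given $d=(d_1,\dots,d_m)$, let $Z_d$ be the set of $L$ with $\dim L_i=d_i$ for all $i$. Every $L\in Z_d$ is the graph of a unique $C$--linear map in
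\[
\bigoplus_{j<i}\Hom_C(L_i,L_j^\perp),
\]
where $L_j^\perp$ is the orthogonal complement in $U_j$. So $Z_d$ is the total space of a complex $P$--vector bundle over the closed manifold
\[
Y_d=\prod_i\Gr_{d_i}(U_i)^C.
\]
The closure of $Z_d$ lies in the union of those $Z_{d'}$ with $d'_1+\dots+d'_i\geq d_1+\dots+d_i$ for all $i$.

We may arrange that each new stage of $B$ adds two copies of one irreducible $U$. Place them first and last, so that the structure map is
\[
Z\lra\Gr(U\oplus U_1\oplus\dots\oplus U_m\oplus U)^C,\qquad L\mapsto U\oplus L\oplus0 .
\]
Its image is a closed union of strata. Adding the remaining strata one at a time, in an order compatible with closures, we get an exhaustive filtration of $B$ by compact semialgebraic sets. The inclusions are equivariant cofibrations \cite{PS}, and the quotients are Thom spaces over the $Y_d$. By the Thom isomorphism, the relative $h_*$--groups are sums of even shifts of summands of the $h_*(Y_d)$.

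By Proposition \ref{prop:reps}(1), $Y_d^O$ is a finite $P$--set, and $Y_d^O\to Y_d$ is a bijection on fixed points for all large subgroups containing $C$. Hence $h_*(Y_d)\cong h_*(Y^O_d)$. This is a retract of a finite sum of modules $(MU^{P'}_*)_{(p)}$ with $P'$ open in $P$, so it is evenly projective by Theorem \ref{thm:abelian}. The long exact sequences of the filtration therefore break up into split short exact sequences, and the result follows by passing to the colimit.
\end{proof}

\subsection{Comparison}

The comparison is by induction, so we assume for the moment that the result is known for smaller groups.

\begin{prop}\label{prop:comparison}
Suppose that $\pi_*^H\mathcal R$ is evenly projective for every proper subgroup $H$. Then $\pi_*^G\mathcal R$ is evenly projective.
\end{prop}
\begin{proof}
Let $U$ be irreducible with $\dim U>1$, and consider the cofibre sequence
\[
S(U)_+\wedge\mathcal R\lra\mathcal R\lra S^U\wedge\mathcal R.
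\]
We claim that $\pi_*^G\mathcal R\to\pi_*^G(S^U\wedge\mathcal R)$ is injective with evenly projective cokernel.

If $U^K=0$ for all large $K$, the first term vanishes by ($\star$). Otherwise, take $H\trianglelefteq I$ as in Proposition \ref{prop:reps}(2). By ($\star$) the first term is $G/H_+\wedge\mathcal R$. The tangent representation of $G/H$ at the identity coset is trivial of dimension one. So the Wirthm\"uller isomorphism gives
\[
\pi_k^G(G/H_+\wedge\mathcal R)\cong\pi_{k-1}^H\mathcal R,
\]
and these groups are concentrated in odd degrees $k$. The map to $\pi_*^G\mathcal R$ factors through $\pi_*^G(G/I_+\wedge\mathcal R)\cong\pi^I_*\mathcal R$, which is concentrated in even degrees. It is therefore zero, and we obtain an exact sequence
\[
0\lra\pi_*^G\mathcal R\lra\pi_*^G(S^U\wedge\mathcal R)\lra\pi^H_{*-2}\mathcal R\lra0 .
\]
This proves the claim. By the Thom isomorphism, the claim also holds for $S^V\wedge\mathcal R\to S^{V\oplus U}\wedge\mathcal R$, for any representation $V$.

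An irreducible representation has $U^C=0$ exactly when $\dim U>1$. Add these representations one at a time, each infinitely often. By \eqref{eq:phi}, the map $\pi_*^G\mathcal R\to\pi_*^P\Phi^C\mathcal R$ is injective, and its cokernel has an exhaustive filtration with projective quotients. So the cokernel is projective. Thus $\pi_*^G\mathcal R$ is a summand of the module in Proposition \ref{prop:commutator}.
\end{proof}

Combining the top part with the first reduction gives the result of this section.

\begin{thm}\label{thm:even}
If $G$ has abelian Sylow $p$--subgroups, then $(MU^G_*)_{(p)}$ is a free $(MU_*)_{(p)}$--module on generators of even degree.
\end{thm}
\begin{proof}
We show that $(MU^G_*)_\fq$ is evenly projective for all $\fq\in X_G$. Closed subgroups satisfy the descending chain condition, so we may assume the corresponding statement for each proper subgroup $H$.

Fix $\fq\in X_G$ and a proper subgroup $H$. The module $(MU^H_*)_\fq$ is obtained from $(MU^H_*)_{(p)}$ by inverting idempotents. So its localisation at $\fq'\in X_H$ is either zero or $(MU^H_*)_{\fq'}$. By Proposition \ref{prop:split} for $H$, it is evenly projective.

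By Lemma \ref{lem:chain} we can write $\fq=\fq(H)$ with $W_GH$ finite of order prime to $p$. If $H\neq G$, then $(MU^G_*)_\fq$ is evenly projective by Proposition \ref{prop:dominant}. If $H=G$, we apply Proposition \ref{prop:comparison}. This completes the induction.

Proposition \ref{prop:split} now shows that $(MU^G_*)_{(p)}$ is evenly projective. The graded ring $(MU_*)_{(p)}$ has a unique maximal homogeneous ideal. So projective graded modules over it are free, by the graded form of Kaplansky's theorem.
\end{proof}

\begin{cor}
For every compact Lie group $G$, each element of odd degree in $MU^G_*$ is killed by a power of $|W|$. If all Sylow subgroups of $G$ are abelian, then $MU^G_*$ is concentrated in even degrees and flat over $MU_*$.
\end{cor}

\section{The free part}\label{sec:odd}

In this section $p$ is odd. We find a finite $p$--group $F$ for which the map
\[
MU_*(BF)\cong\pi_*^F(EF_+\wedge MU_F)\lra MU^F_*
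\]
is non-zero in an odd degree. We first construct a torsion summand in Morava $E$--theory, and then lift it through the norm map.

\subsection{A torsion summand}

Let $E$ be the Morava $E$--theory of the Honda formal group of height $2$ over $\F_{p^2}$. It is an even periodic, Landweber exact $E_\infty$--ring, with $\pi_0E=R=\mathbb W(\F_{p^2})[[u_1]]$. Let $\fm=(p,u_1)$ and $\overline E=E/(p,u_1)$. As a spectrum, $\overline E$ is a finite sum of even shifts of $K(2)$. Tensor products of $E$--modules are taken over $E$.

For a finite group $F$, the $E$--module $E^{BF}$ has finitely generated homotopy groups \cite{HS}. Since $R$ is regular local, it is a finite cell module. We have $\overline E\otimes E^{BF}\simeq\overline E^{BF}$. The K\"unneth map $E^{BF}\otimes E^{BF'}\to E^{B(F\times F')}$ is a map of finite modules and an equivalence modulo $\fm$, so it is an equivalence. We rely on the following result.

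\begin{thm}[I.~Kriz \cite{Kriz}, Kriz--Lee \cite{KL}]\label{thm:kriz}
Let $p$ be odd and let $\Pi$ be a Sylow $p$--subgroup of $GL_4(\F_p)$. Then $K(2)^*(B\Pi)$ is non-zero in some odd degree.
\end{thm}

Let $Y=E^{B\Pi}$, and let $\rho$ be the generic rank of the $R$--module $\pi_0Y$.

\begin{lem}\label{lem:generic}
For each prime ideal $\mathfrak p\neq\fm$ of $R$, the module $(\pi_0Y)_{\mathfrak p}$ is free of rank $\rho$ and $(\pi_1Y)_{\mathfrak p}=0$. The even part of $K(2)^*(B\Pi)$ has dimension greater than $\rho$ over $K(2)^*$.
\end{lem}
\begin{proof}
For $t=0,1$ let $L_t=L_{K(t)}E$. The character theorems of Hopkins, Kuhn and Ravenel \cite{HKR} and of Stapleton \cite{Sta} give a faithfully flat $\pi_0L_t$--algebra $C_t$ and an isomorphism
\[
C_t\otimes_RE^*(B\Pi)\cong\prod C_t\otimes_{\pi_0L_t}L_t^*(BZ).
\]
The product is over the conjugacy classes of commuting $(2-t)$--tuples in $\Pi$, and $Z$ is the centraliser of the tuple.

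Each $L_t^*(BZ)$ is finitely generated and free on even generators. For $t=0$ this is clear. For $t=1$ it holds because $\pi_0L_1$ is a complete discrete valuation ring with uniformiser $p$, and $K(1)^*(BZ)$ is finite--dimensional and even \cite{Kuhn}. The rings $\pi_0L_0$ and $\pi_0L_1$ are flat over $R$, and their spectra cover the complement of $\fm$. The first statement follows by faithfully flat descent.

For any finite cell module $Y'$ we have
\[
\dim\pi_0(\overline E\otimes Y')-\dim\pi_1(\overline E\otimes Y')=\operatorname{rank}\pi_0Y'-\operatorname{rank}\pi_1Y',
\]
since both sides are additive in cofibre sequences and agree for $E$. For $Y'=Y$ the right hand side is $\rho$. Theorem \ref{thm:kriz} now gives the second statement.
\end{proof}

\begin{prop}\label{prop:summand}
For some power $F$ of $\Pi$, the $E$--module $E^{BF}$ has a retract $Z$ such that $\pi_0Z$ and $\pi_1Z$ have finite length and $\pi_1Z\neq0$.
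\end{prop}
\begin{proof}
Put $a=\rho+1$ and consider the partition
\[
\lambda=\big((p-1)a,\ (p-1)(a-1),\ \dots,\ p-1\big)
\]
of $k=(p-1)a(a+1)/2$. Its first column hook lengths are $p-1,2p-1,\dots,ap-1$, so it is a $p$--core. By the hook length formula, the degree of the associated character of $\Sigma_k$ is divisible by the $p$--part of $k!$. The central idempotent $e_\lambda$ therefore lies in $\Z_{(p)}[\Sigma_k]$.

By Schur--Weyl duality, $e_\lambda(\Q^n)^{\otimes k}$ is non-zero exactly when $n\geq a$. The summand $e_\lambda(\Z_{(p)}^n)^{\otimes k}$ is a free module, so the same criterion holds over every non-zero commutative $\Z_{(p)}$--algebra.

Let $Z_0$ be the retract of $Y^{\otimes k}\simeq E^{B\Pi^k}$ cut out by $e_\lambda$. By Lemma \ref{lem:generic} and $\rho<a$, its homotopy groups vanish at every prime $\mathfrak p\neq\fm$. So they have finite length. As $p$ is odd, $K(2)$ is homotopy commutative, and the isomorphism $K(2)^*(B\Pi^k)\cong K(2)^*(B\Pi)^{\otimes k}$ is $\Sigma_k$--equivariant. The even part of $K(2)^*(B\Pi)$ has dimension at least $a$, so $e_\lambda$ is non-zero on this tensor power. Hence $Z_0\neq0$.

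If $\pi_1Z_0\neq0$, take $Z=Z_0$ and $F=\Pi^k$. Otherwise take $Z=Z_0\otimes Z_0$ and $F=\Pi^{2k}$, and put $M=\pi_0Z_0$. The K\"unneth spectral sequence lies in homological degrees at most $2$ and in even internal degrees. So it collapses, and $\pi_1Z\cong\operatorname{Tor}_1^R(M,M)$.

The alternating sum of the lengths of $\operatorname{Tor}_i^R(M,M)$ is zero. Indeed, by additivity in each variable it suffices to consider the residue field, where the sum is $1-2+1$. Since $M\otimes_RM\neq0$, we conclude that $\operatorname{Tor}_1^R(M,M)\neq0$.
\end{proof}

\subsection{The norm map}

For a spectrum $X$ with trivial $F$--action there is a natural cofibre sequence
\[
X\wedge BF_+\lra X^{BF}\lra X^{tF},
\]
whose first map is the norm. Greenlees and Sadofsky \cite{GS} proved that $K(n)^{tF}\simeq0$ for every finite group $F$. Hence $\overline E\otimes E^{tF}\simeq\overline E^{tF}\simeq0$.

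\begin{lem}\label{lem:norm}
For $F$ as in Proposition \ref{prop:summand}, the norm $E_1(BF)\to\pi_1E^{BF}$ is non-zero.
\end{lem}
\begin{proof}
The module $Z$ is dualisable, and its endomorphism ring has finite length over $R$. So $p$ and $u_1$ act nilpotently on $Z$, and hence on the mapping spectrum $J=F_E(Z,E^{tF})\simeq DZ\otimes E^{tF}$. We also have $J/(p,u_1)\simeq0$. Thus $u_1$ is both invertible and nilpotent on $J/p$, so $J/p\simeq0$. The same argument with $p$ gives $J\simeq0$. The split inclusion $Z\to E^{BF}$ therefore lifts through the norm, and it is non-zero on $\pi_1$.
\end{proof}

\begin{thm}\label{thm:odd}
For each odd prime $p$ there are a finite $p$--group $F$ and a closed stably complex free $F$--manifold of odd dimension whose class in $MU^F_*$ is non-zero and of $p$--power order.
\end{thm}
\begin{proof}
Take $F$ as in Lemma \ref{lem:norm}. By Landweber exactness, $E_*(BF)\cong E_*\otimes_{MU_*}MU_*(BF)$. The norm is $E_*$--linear and $E_*$ is even. So some $x\in MU_*(BF)$ of odd degree has non-zero image in $\pi_*E^{BF}$. By naturality of the norm, this image is given by the composite
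\[
MU_*(BF)\cong\pi_*^F(EF_+\wedge MU_F)\lra MU^F_*\lra\pi_*MU^{BF}\lra\pi_*E^{BF}.
\]
Hence $x$ is non-zero in $MU^F_*$. It has $p$--power order, as does every odd class in $MU_*(BF)$.

Finally, $x$ is represented by a principal $F$--bundle over a closed stably complex manifold. The total space is a free stably complex $F$--manifold, and its Pontryagin--Thom class is the image of $x$ in $MU^F_*$ \cite{tD70}.
\end{proof}

\section{The unitary groups}\label{sec:unitary}

It remains to apply the second reduction. We construct a semisimple subgroup of $U(n)$ which has a single fixed point on the coset space of its normaliser, and whose Weyl group retracts onto a given finite group $F$.

By Frucht's theorem \cite{Fru}, $F$ is the automorphism group of a finite simple graph without isolated vertices. Let $\mathcal V$ and $\mathcal E$ be its sets of vertices and edges.

\begin{prop}\label{prop:graph}
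Let $n\geq4|\mathcal E|+3$, and let $G$ be $U(n)$, $SU(n)$ or $PU(n)$. There are subgroups $H\trianglelefteq N\subseteq G$ such that $(G/N)^H$ is a single point and $F$ is a retract of $N/H$.
\end{prop}
\begin{proof}
Put $m=n-4|\mathcal E|\geq3$. For $i\in\mathcal V$, let $V_i$ be the standard representation of the $i$th factor of $SU(2)^{\mathcal V}$. The group $SU(2)^{\mathcal V}\times SU(m)$ acts with finite kernel on
\[
\C^n=\Big(\bigoplus_{\{i,j\}\in\mathcal E}V_i\otimes V_j\Big)\oplus\C^m .
\]
Let $H\subseteq SU(n)$ be its image, and let $N$ be the normaliser of $H$ in $U(n)$.

The displayed summands are irreducible and pairwise non-isomorphic, so the centraliser of $H$ is a torus. As $H$ is semisimple, the identity component of $N$ is generated by $H$ and this torus. Its commutator subgroup is therefore $H$. If $g^{-1}Hg\subseteq N$, then $g^{-1}Hg$ is connected and perfect, so it lies in $H$. By dimension it equals $H$, and so $g\in N$. This shows that $(U(n)/N)^H$ is a single point.

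The group $N$ permutes the simple ideals of the Lie algebra of $H$. Since $m\geq3$, it permutes those indexed by $\mathcal V$ among themselves. Two vertices are adjacent exactly when the two ideals act non-trivially on a common irreducible summand of $\C^n$. So $N$ acts by automorphisms of the graph, and we obtain a homomorphism $N\to F$. It is trivial on $H$ and on the scalars.

To construct a section, let $f\in F$ act on the first summand through the maps $V_i\otimes V_j\to V_{f(i)}\otimes V_{f(j)}$ given by the identity of $\C^2$ on each factor. This is an action by permutation matrices, with determinant $\delta(f)=\pm1$. Let $f$ act on $\C^m$ by $\operatorname{diag}(\delta(f),1,\dots,1)$. The result is a homomorphism $F\to N\cap SU(n)$ which splits $N\to F$.

This proves the statement for $U(n)$. For $SU(n)$ use $H$ and $N\cap SU(n)$, and for $PU(n)$ use the images of $H$ and $N$. Since $N$ contains the scalars, the coset space is $U(n)/N$ in all three cases.
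\end{proof}

\begin{thm}\label{thm:unitary}
Let $G$ be $U(n)$, $SU(n)$ or $PU(n)$. For every finite group $F$ and all sufficiently large $n$, the $MU_*$--module $MU^F_*$ is a retract of $MU^G_*$. For each odd prime $p$ and all sufficiently large $n$, the ring $MU^G_*$ contains non-zero $p$--torsion of odd degree.
\end{thm}
\begin{proof}
Take $H\trianglelefteq N$ as in Proposition \ref{prop:graph}. Inflation along $N/H\to F$ and restriction along its section exhibit $MU^F_*$ as a retract of $MU_*^{N/H}$. By Proposition \ref{prop:normaliser}, the latter is a retract of $MU^G_*$. For the last statement, take the group $F$ of Theorem \ref{thm:odd}.
\end{proof}

\end{document}
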